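# Compactness and interpolation beyond first-order logic

Claude

*Autonomous unpublished manuscript*

## Introduction

First-order logic satisfies both the compactness theorem and Craig's interpolation theorem. Many stronger logics retain one of the two. This paper constructs, from a measurable cardinal, a stronger logic which is countably compact and has interpolation.

The question behind it is Tarski's problem of logicality, which Breiner takes up in [3, §1.6]. He characterizes the definable sets by invariance and compactness, relative to a topology which is itself generated by first-order formulas. Lindström's theorem [11] needs no such input: first-order logic is the strongest logic with countable compactness and the downward Löwenheim–Skolem property. A problem going back to the 1970s asks whether the second hypothesis can be traded for interpolation. *Is there a countably compact proper extension of first-order logic with the interpolation property?* See [1] and [19] for its history.

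The familiar countably compact extensions, such as those by the quantifier "uncountably many" [10] or by cofinality quantifiers [15], lack interpolation (cf. [1], [14]). Shelah [16] found a compact logic with Beth's property, but interpolation fails there too. On the other side, $L_{\omega_1\omega}$ [12] and Shelah's $L^1_\kappa$ [17] have interpolation, but they define finiteness. To our knowledge, no example was known under any set-theoretic hypothesis.

**Main Theorem.** *Let $\kappa$ be a measurable cardinal. There is a regular logic $\mathcal L^\sharp$, whose sentences are finite strings, with the following properties.*

1. *It properly extends first-order logic. It expresses "there are at least $\kappa$ many" and all the Magidor–Malitz quantifiers at $\kappa$.*
2. *Every finitely satisfiable set of fewer than $\kappa$ sentences has a model.*
3. *It satisfies Craig's interpolation theorem.*
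4. *Its valid sentences in any finite vocabulary are recursively enumerable.*

We do not know how to remove the measurable cardinal, and we do not settle the corresponding problem for full compactness.

### Index orders as functors: flowers

The first chapter is combinatorial. It studies certain functors from linear orders to linear orders, which we call flowers after Girard [8]. The finite ones have a generic limit $Q$. The key result is an absorption theorem: the composite $Q\circ Y$ is again generic whenever $Y$ has enough points to name its own cuts.

### Structures as diagrams: absorption

The second chapter considers diagrams of structures indexed by finite linear orders, as in Ehrenfeucht & Mostowski [5] and Gaifman [7]. A diagram of $\tau$-structures is itself a first-order structure in a vocabulary $\tau^\sharp$, much as a homomorphism is a model of the copower theory in [3, §3.5].

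A diagram $F$ can be composed with a generic flower $Y$. The composite is an infinite union, so its theory would seem to be beyond first-order control. The absorption theorem supplies that control, in the form of a first-order theory $\mathbb A_\tau$ whose models satisfy $F\equiv F\circ Y$.

### Iterated ultrapowers and the logic $\mathcal L^\sharp$

The finite iterated ultrapowers of a structure $B$ by a normal measure form a diagram $\mathrm{Ult}(B)$. In the third chapter we set $B^\sharp=\mathrm{Ult}(B)\circ Q$ and define $\mathcal L^\sharp$ to be the first-order logic of $B^\sharp$. We then prove a representation theorem: every small model of $\mathbb A_\tau$ is elementarily equivalent to some $B^\sharp$.

Iterated ultrapowers were related to interpolation by Shelah [18], in his study of $L^1_\kappa$. The passage from auxiliary first-order models to standard ones follows the pattern of Keisler [10].

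### Applications

The last chapter derives the Main Theorem from the representation.

- **Compactness and completeness.** These transfer directly from first-order logic.
- **Interpolation.** A diagram in the union of two vocabularies can be represented as soon as it satisfies the axioms for each vocabulary separately. Since no axiom mixes the two, Craig's theorem transfers as well.
- **Expressive power.** We define the quantifiers of Magidor & Malitz [13].

## A Note on Terminology

We work in ZFC. Vocabularies are many-sorted, sorts are non-empty, and $\top$ and $\bot$ count as sentences. We write $n=\{0,\dots,n-1\}$, and "increasing" means strictly increasing.

Following [1, Ch. II], a *logic* assigns to each vocabulary a set of sentences and a satisfaction relation which is invariant under isomorphism, reduct and renaming. It is *regular* if it contains the atomic sentences and is closed under Boolean operations, existential quantification of a constant, relativization, and substitution of formulas for symbols.

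| Notation | Meaning |
|---|---|
| $\Gamma$ | the automorphism group of $(\mathbb Q,<)$, ordered pointwise |
| $s$ | a finite subset of $\mathbb Q$ |
| $\Gamma_s$ | the pointwise stabilizer of $s$ |
| $\equiv$, $\preceq$ | first-order equivalence and elementary extension |

# Chapter 1. Flowers

In this chapter we introduce flowers, construct the generic flower and prove the absorption theorem. No large cardinals are involved.

## 1.1 Orders with finite supports

When $\Gamma$ acts on a set, we say that $s$ *supports* $y$ if $\Gamma_s$ fixes $y$. It is a standard fact that the intersection of two finite supports is a support (cf. [2]). Hence a finitely supported $y$ has a least support $\operatorname{supp}y$. We have $\operatorname{supp}(\pi y)=\pi(\operatorname{supp}y)$, and the stabilizer of $y$ is exactly $\Gamma_{\operatorname{supp}y}$. The *height* of $y$ is
$$h(y)=\max\operatorname{supp}y,$$
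with $h(y)=-\infty$ when the support is empty.

**Definition 1.1.1.** A *$\Gamma$-order* is a linear order $Y$ on which $\Gamma$ acts by automorphisms, so that every point has a finite support. It is a *flower* if

- **(M)** $\pi y\ge y$ whenever $\pi\ge\mathrm{id}$, and
- **(H)** $y<y'$ whenever $h(y)<h(y')$.

An *embedding* is an increasing equivariant map. A flower is *orbit-finite* if it has finitely many $\Gamma$-orbits. It is *pointed* if there is an embedding $\iota:\mathbb Q\to Y$. In that case $\operatorname{supp}\iota(r)=\{r\}$, so $Y$ has points of every rational height.

Write $Y(s)$ for the set of points supported by $s$. Each orbit is isomorphic to the set of increasing $k$-tuples of rationals, for some $k$. So if $Y$ is orbit-finite, then $Y(s)$ is finite, $Y$ has finitely many $\Gamma_s$-orbits, and each finite power of $Y$ has finitely many $\Gamma$-orbits. In particular, $Y$ is described by a finite table.

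An increasing map $s\to s'$ extends to an element of $\Gamma$, and the induced map $Y(s)\to Y(s')$ does not depend on the extension. Thus $Y$ is a functor on finite linear orders. We extend it to all linear orders $X$ by directed colimits, so that $Y(\mathbb Q)=Y$.

Every point of $Y(X)$ can be written uniquely as $d[\bar x]$, where $d\in Y$ has least support $\{0,\dots,k-1\}$ and $\bar x$ is an increasing $k$-tuple from $X$. We call $\bar x$ the *$X$-support* of the point. The comparison of $d[\bar x]$ with $d'[\bar x']$ depends only on $d$, $d'$ and the order pattern of $\bar x,\bar x'$.

**Lemma 1.1.2.** *Let $Y$ be a flower.*

1. *If $\bar x\le\bar x'$ coordinatewise, then $d[\bar x]\le d[\bar x']$.*
2. *$\Gamma_s$ is directed, and $\pi\le\pi'$ implies $\pi y\le\pi'y$.*
3. *If $y\notin Y(s)$, then the orbit $\Gamma_sy$ has no largest element.*

*Proof.* For (1) we may take $X=\mathbb Q$. There is then a piecewise linear $\pi\ge\mathrm{id}$ with $\pi\bar x=\bar x'$. For (2), the pointwise maximum of two automorphisms is an automorphism, and $\pi\le\pi'$ gives $\pi'\pi^{-1}\ge\mathrm{id}$. For (3), let $\pi\in\Gamma_s$ move every rational outside $s$ upward. It changes the support of each point outside $Y(s)$, and so moves that point strictly upward. ∎

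By (2) it makes sense to say that something holds for all *large* $\pi\in\Gamma_s$.

Given flowers $D$ and $Y$, their *composite* $D\circ Y$ is the order $D(Y)$ with the action $\pi\cdot d[\bar y]=d[\pi\bar y]$. The support of $d[\bar y]$ is the union of the supports of the $y_j$, so
$$(D\circ Y)(s)=D(Y(s)).$$
When $\bar y$ is non-empty, the height of $d[\bar y]$ is the height of its last coordinate. Hence (H) for $Y$ and $D$ gives (H) for $D\circ Y$, while Lemma 1.1.2(1) gives (M). So the composite is a flower. It is orbit-finite, or pointed, when both factors are.

**Lemma 1.1.3 (Insertion).** *Let $Y$ and $Z$ be flowers, and let $\gamma$ be an equivariant map from $Z$ to the initial segments of $Y$. Suppose that $\gamma(z)$ contains every point of height less than $h(z)$ and no point of greater height. Order $Y\sqcup Z$ by placing $z$ between $\gamma(z)$ and its complement, and use the order of $Z$ for points with the same $\gamma(z)$. The result is a flower.*

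*Proof.* The order is linear and invariant. Condition (H) holds for mixed pairs by assumption. If $h(z)<h(z')$, then $\gamma(z)\subseteq\gamma(z')$ and $z<z'$ in $Z$, so $z<z'$ in the new order.

Now let $\pi\ge\mathrm{id}$. Since $\pi^{-1}y\le y$ for all $y\in Y$, we have $\gamma(\pi z)=\pi\gamma(z)\supseteq\gamma(z)$. Also $\pi z\ge z$ in $Z$. This gives (M). ∎

**Corollary 1.1.4 (Amalgamation).** *Two flowers $Y_1,Y_2$ containing a flower $Y_0$ embed over $Y_0$ in a flower with underlying set $Y_1\sqcup(Y_2\setminus Y_0)$.*

*Proof.* Insert $Z=Y_2\setminus Y_0$ into $Y_1$, using
$$\gamma(z)=\{y\in Y_1 : h(y)<h(z),\ \text{or}\ y\le y_0<z\text{ for some }y_0\in Y_0\}.$$
The map $\gamma$ is monotone, and $\gamma(z)\cap Y_0=\{y_0:y_0<z\}$. So the order of $Y_2$ is preserved. ∎

## 1.2 Cuts and closed flowers

**Definition 1.2.1.** An *$s$-cut* of a flower is a proper initial segment, possibly empty, which is invariant under $\Gamma_s$. A *cut* is an $s$-cut for some $s$.

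A flower $Y$ is *closed* if it is pointed and satisfies the following condition: whenever the whole orbit $\Gamma_sy$ lies strictly below $y'$, there is $z\in Y(s)$ with $y\le z\le y'$.

For example, $\mathbb Q$ is closed.

**Lemma 1.2.2.** *Given a point $y$ of a flower, let $s'\subseteq s$ consist of the points $\min\{r\in s:r\ge x\}$, for those $x\in\operatorname{supp}y$ where the minimum exists. Then $\Gamma_sy$ is cofinal in $\Gamma_{s'}y$.*

*Proof.* Let $\pi\in\Gamma_{s'}$ and $x\in\operatorname{supp}y$. If $x\in s$, then $\pi x=x$. Otherwise $\pi x$ lies below the next point of $s$ after $x$, if there is one. So a large $\pi'\in\Gamma_s$ dominates $\pi$ on $\operatorname{supp}y$, and $\pi'y\ge\pi y$ by Lemma 1.1.2(1). ∎

**Proposition 1.2.3.** *Let $K$ be a pointed orbit-finite flower.*

1. *The cuts of $K$, ordered by inclusion, form an orbit-finite flower. A cut $c$ contains every point of height less than $h(c)$ and no point of greater height.*
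2. *The flower $K^+$ obtained by inserting these cuts into $K$, with $\gamma(c)=c$, is closed.*

*Proof.* (1) An $s$-cut is a union of $\Gamma_s$-orbits, so there are finitely many $s$-cuts. For the same reason, a non-empty $s$-cut $c$ is generated, as an initial segment, by a single orbit $\Gamma_sy$. By Lemma 1.2.2 it is supported by $s'$, whose size is at most $|\operatorname{supp}y|$. Supports of cuts therefore have bounded size, and there are finitely many orbits of cuts.

Now take $s=\operatorname{supp}c$ and $q=h(c)$. The $\Gamma_s$-orbit of a point of height greater than $q$ is cofinal in $K$, so no such point belongs to $c$. If $s$ is non-empty, then minimality gives $s'=s$. Hence $q$ is the least point of $s$ at or above some $x\in\operatorname{supp}y$. For each $r<q$, a large $\pi\in\Gamma_s$ then satisfies $h(\pi y)>r$. So $c$ contains every point of height less than $q$.

If $h(c)<h(c')$, then a point of intermediate height belongs to $c'\setminus c$. This proves (H), and (M) holds for initial segments as in Lemma 1.1.3.

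(2) Suppose that $\Gamma_sy$ lies below $y'$ in $K^+$, and put
$$c=\{x\in K : x\le\pi y\text{ for some }\pi\in\Gamma_s\}.$$
If $y'\in K$, then $y'\notin c$. If $y'$ is a cut, then $c\subseteq y'$. In either case $c$ is an $s$-cut, so it is a point of $K^+(s)$, and $y\le c\le y'$. ∎

## 1.3 Generic flowers

**Definition 1.3.1.** A flower $Y$ is *generic* if, for all orbit-finite flowers $P\subseteq P'$, every embedding $P\to Y$ extends to $P'$. We allow $P$ to be empty.

Up to isomorphism there are countably many orbit-finite flowers, and there are finitely many embeddings between any two. So Corollary 1.1.4 and the usual Fraïssé construction give a countable generic flower. **We fix one and call it $Q$.**

A generic flower is pointed. By Proposition 1.2.3, it is the directed union of its closed orbit-finite subflowers containing any chosen copy of $\mathbb Q$.

**Proposition 1.3.2.** *If $D$ is a pointed flower and $Y$ is generic, then $D\circ Y$ is closed.*

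*Proof.* The composite is pointed. Suppose that $\Gamma_su$ lies below $u'$, where $u=d[y_1,\dots,y_k]$. Choose a pointed orbit-finite $K\subseteq Y$ containing the $Y$-supports of $u$ and $u'$.

For $y_j\notin Y(s)$, let $c_j$ be the initial segment of $K$ generated by $\Gamma_sy_j$. It is proper, because otherwise the heights of the points $\pi u$ would be unbounded. By genericity, $Y$ contains over $K$ the flower obtained by inserting $k$ consecutive copies of every cut of $K$. Let $z_j$ be the $j$th copy of $c_j$. For $y_j\in Y(s)$, put $z_j=y_j$.

The tuple $\bar z$ is increasing, lies in $Y(s)$, and dominates $\bar y$. For large $\pi\in\Gamma_s$, the tuples $\pi\bar y$ and $\bar z$ have the same order pattern relative to the $Y$-support of $u'$, by Lemma 1.1.2(2) and (3). Since $\pi u<u'$, we get $u\le d[\bar z]<u'$. The point $d[\bar z]$ is supported by $s$. ∎

## 1.4 The absorption theorem

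We first show that the cuts of a composite can be filled by enlarging the outer factor.

**Lemma 1.4.1.** *Let $Y$ be closed, and let $D$ and $K\subseteq Y$ be pointed orbit-finite flowers. There is an equivariant map $c\mapsto\tilde c$ from the cuts of $D\circ K$ to $D^+(Y)\setminus D(Y)$ such that*
$$c=\{v\in D(K):v<\tilde c\}.$$

*Proof.* The stabilizer of $c$ is $\Gamma_s$, where $s=\operatorname{supp}c$. So it is enough to find a suitable $\tilde c$ in $D^+(Y(s))$, for one $c$ in each orbit. If $c$ is empty, take the empty cut of $D$. Otherwise $c$ is generated by the $\Gamma_s$-orbit of some $u=d[\bar y]$.

A point of $Y(s)$ lying between $y$ and $y'$ lies between their whole $\Gamma_s$-orbits, and $K$ has finitely many such orbits. Since $Y$ is closed, there is therefore a finite set $w$, with $K(s)\subseteq w\subseteq Y(s)$, which meets $[y,y']$ whenever $y,y'\in K$ and $\Gamma_sy$ lies below $y'$. Together with Lemma 1.1.2, this gives:

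> (∗) If $y,y'\in K$ lie in the same open interval determined by $w$, then $\pi y>y'$ for all large $\pi\in\Gamma_s$.

No coordinate of $\bar y$ lies above all of $w$. Otherwise its orbit would be cofinal in $K$ by (∗), and $c$ would not be proper.

Identify $w\cup\bar y$ with a subset of $\mathbb Q$, so that $u$ becomes a point of $D$. Consider the initial segment of $D$ generated by $\Gamma_wu$. It is proper by the previous paragraph, so it is a $w$-cut. It defines a point $\tilde c\in D^+(w)\subseteq D^+(Y(s))$, which does not depend on the identification.

Let $v\in D(K)$, and extend the identification to its $Y$-support. Then $v<\tilde c$ if and only if $v\le d[\rho\bar y]$ for large $\rho\in\Gamma_w$. For such $\rho$, the coordinates of $\bar y$ in $w$ stay fixed. Every other coordinate stays in its interval and passes above all points of the $Y$-support of $v$ in that interval. By (∗), this is also the position of $\pi\bar y$ for large $\pi\in\Gamma_s$. Hence $v<\tilde c$ if and only if $v\le\pi u$ for large $\pi\in\Gamma_s$, that is, if and only if $v\in c$. ∎

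**Theorem 1.4.2 (Absorption).** *If $Y$ is a closed flower, then $Q\circ Y$ is generic.*

*Proof.* Let $P\subseteq Q\circ Y$ and $P'\supseteq P$ be orbit-finite. Choose pointed orbit-finite flowers $D\subseteq Q$ and $K\subseteq Y$ with $P\subseteq D\circ K$. By amalgamation we may assume that $P=D\circ K$. We will construct an orbit-finite flower $D'\supseteq D$ and embed $P'$ in $D'\circ Y$ over $P$. This suffices, because $D'$ embeds in $Q$ over $D$.

Give the set
$$Z=\{(d,p)\in D^+\times P' : h(p)=h(d)\ \text{or}\ h(p)=-\infty\}$$
the lexicographic order. Since $h(d,p)=h(d)$, it is an orbit-finite flower. Let $D'$ be obtained by inserting $Z$ into $D^+$, with $\gamma(d,p)=\{x:x\le d\}$.

The new points of $D'(Y)$ are the pairs $(d,p)\in D^+(Y)\times P'(Y)$ in which the $Y$-support of $p$ is empty or has the same maximum as that of $d$. The pairs with first coordinate $d$ come immediately after $d$, ordered by their second coordinates.

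Each $z\in P'\setminus P$ determines a cut $c_z=\{v\in P:v<z\}$. Let $d_z\in D^+\circ Y$ be the point assigned to it by Lemma 1.4.1. The points $z$ and $d_z$ lie in the same cut of $P$, and $P$ has points of every rational height. So (H) gives $h(d_z)=h(z)$.

If $z$ has empty support, put $z^*=(d_z,z)$. Otherwise write $z=p[r_1,\dots,r_k]$, and let $y_z$ be the largest point in the $Y$-support of $d_z$. Then $h(y_z)=r_k$. Fixing an embedding $\iota:\mathbb Q\to Y$, put
$$z^*=\big(d_z,\ p[\iota(r_1),\dots,\iota(r_{k-1}),y_z]\big).$$
The tuple in brackets is increasing by (H), so $z^*\in D'(Y)$.

The map $z\mapsto z^*$ is equivariant, and $z^*$ lies in the cut $c_z$ of $P$. It remains to compare two points $z,z'$ in the same cut. They have the same $d_z$, and hence the same height $q$. If $q=-\infty$, their order is clearly preserved. Otherwise their second coordinates are obtained by applying $P'$ to a single increasing map $(-\infty,q]\to Y$, namely the map sending $r<q$ to $\iota(r)$ and $q$ to $y_z$. So their order is preserved in this case too. ∎

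# Chapter 2. Diagrams of structures

In this chapter we turn the absorption theorem into a first-order theory.

## 2.1 Diagrams as structures

**Definition 2.1.1.** A *diagram* of $\tau$-structures is a functor $F$ from the orders $n\ge0$ and increasing maps to $\tau$-structures and embeddings.

The vocabulary $\tau^\sharp$ contains a disjoint copy of $\tau$ for each $n$, called *level $n$*. For each sort of $\tau$ and each increasing map $m\to n$, it also contains a function symbol from the copy of that sort at level $m$ to its copy at level $n$.

Thus a diagram is a $\tau^\sharp$-structure satisfying the evident first-order axioms. Notice that
$$(\tau_1\cap\tau_2)^\sharp=\tau_1^\sharp\cap\tau_2^\sharp,\qquad(\tau_1\cup\tau_2)^\sharp=\tau_1^\sharp\cup\tau_2^\sharp .$$

As before, directed colimits extend $F$ to all linear orders $X$. Every element of $F(X)$ has the form $a[\bar x]$, where $a\in F(k)$ and $\bar x$ is an increasing $k$-tuple. The representation need not be unique. The truth of an atomic formula at such elements depends only on the $a$'s and on the order pattern of the tuples. The formation of $F(X)$ commutes with reducts.

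If $Y$ is a diagram of linear orders, for example a flower, then $F\circ Y$ denotes the diagram $n\mapsto F(Y(n))$. Composition is associative up to natural isomorphism, and $F\circ\mathbb Q=F$.

**Lemma 2.1.2.** *If $Y\subseteq Y'$ are generic flowers, then $F\circ Y\preceq F\circ Y'$ as $\tau^\sharp$-structures, for every diagram $F$.*

*Proof.* The structure $F\circ Y$ is the directed union of its substructures $F\circ P$, for orbit-finite $P\subseteq Y$. The same holds for $Y'$. An isomorphism between orbit-finite subflowers of $Y$ and $Y'$ induces an isomorphism between the corresponding substructures. By genericity, these isomorphisms form a back-and-forth system. The system includes the identity on each $F\circ P$ with $P\subseteq Y$. ∎

## 2.2 Absorbing diagrams

**Definition 2.2.1.** A diagram $F$ is *absorbing* if the map $F\circ K\to F\circ K'$ is elementary for all closed orbit-finite flowers $K\subseteq K'$.

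**Proposition 2.2.2.** *The absorbing diagrams are the models of a first-order $\tau^\sharp$-theory $\mathbb A_\tau$. When $\tau$ is finite, this theory is recursively enumerable.*

*Proof.* Each $K(n)$ is finite. So level $n$ of $F\circ K$ is level $|K(n)|$ of $F$, and the maps of $F\circ K$ are among the maps of $F$. Every formula about $F\circ K$ thus translates into a formula about $F$. The components of $F\circ K\to F\circ K'$ are also maps of $F$. For each formula, one sentence therefore says that this embedding preserves it.

An orbit-finite $\Gamma$-order is given by a finite table. Conditions (M) and (H), and the property of being an embedding, concern finitely many order patterns. By Lemma 1.2.2, closedness need only be tested on sets $s$ no larger than the largest support, so it too concerns finitely many patterns. Hence the inclusions $K\subseteq K'$ can be listed effectively. ∎

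**Theorem 2.2.3.**

1. *For every diagram $E$, the diagram $E\circ Q$ is absorbing.*
2. *If $F$ is absorbing and $Y$ is generic, then $F\equiv F\circ Y$.*

*Proof.* (1) Let $K\subseteq K'$ be closed and orbit-finite. By Theorem 1.4.2, the flowers $Q\circ K\subseteq Q\circ K'$ are generic. By Lemma 2.1.2, $E\circ Q\circ K\preceq E\circ Q\circ K'$.

(2) Fix a copy of $\mathbb Q$ in $Y$. Then $F\circ Y$ is the union of the structures $F\circ K$, where $K$ ranges over the closed orbit-finite flowers with $\mathbb Q\subseteq K\subseteq Y$. This system is directed and elementary, and it includes $F\circ\mathbb Q=F$. So $F\preceq F\circ Y$. ∎

# Chapter 3. The logic $\mathcal L^\sharp$

In this chapter we attach an absorbing diagram to every structure, and show that every small absorbing diagram arises in this way up to elementary equivalence. **From now on $\kappa$ is a measurable cardinal and $U$ is a normal measure on $\kappa$.**

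## 3.1 The ultrapower diagram

Let $[H]^n$ denote the set of increasing $n$-tuples from $H$. We use two standard facts (cf. [9, Chs. 10 and 19]).

- **Rowbottom's theorem.** The sets $[H]^n$ with $H\in U$ generate a $\kappa$-complete ultrafilter $U^n$ on $[\kappa]^n$.
- **The Fubini property.** A set $X$ belongs to $U^{m+n}$ if and only if, for $U^m$-almost all $\bar\alpha$, it contains $\bar\alpha\bar\beta$ for $U^n$-almost all $\bar\beta$.

**Definition 3.1.1.** For a structure $B$, let $\mathrm{Ult}(B)$ be the diagram whose level $n$ is the ultrapower $B^{[\kappa]^n}/U^n$. An increasing map $m\to n$ acts through the corresponding projection $[\kappa]^n\to[\kappa]^m$.

The maps of this diagram are elementary, and $\mathrm{Ult}(B)(0)=B$. We write $\mathrm{Ult}(\kappa)$ for the diagram of the linear order $(\kappa,<)$.

**Lemma 3.1.2.** *$\mathrm{Ult}(\kappa)$ is a pointed flower.*

*Proof.* Consider the $\Gamma$-order $\mathrm{Ult}(\kappa)(\mathbb Q)$. We first check that the points supported by $s$ are exactly those of $\mathrm{Ult}(\kappa)(s)$. Suppose that $t\in\mathrm{Ult}(\kappa)(s)$ is supported by $s\setminus\{x\}$. Then $t$ is unchanged when $x$ is moved slightly. So for some $H\in U$, a function representing $t$ agrees on any two tuples from $H$ which differ only at the coordinate $x$. Hence $t\in\mathrm{Ult}(\kappa)(s\setminus\{x\})$. Removing coordinates one at a time proves the claim.

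For (M), suppose that $\pi\ge\mathrm{id}$ and $\pi t<t$. Then $\pi^{m+1}t<\pi^mt$ for every $m$. Each of these inequalities holds pointwise on the tuples from some $H_m\in U$. The set $\bigcup_m\pi^m(\operatorname{supp}t)$ is a finite union of non-decreasing sequences, so it is countable and well-ordered. Embedding it in $\bigcap_mH_m$ produces an infinite descending sequence of ordinals, which is impossible.

For (H), suppose that $h(t)<h(t')=q$ but $t'\le t$. Represent both points by functions of the coordinates in $s=\operatorname{supp}t\cup\operatorname{supp}t'$. The last of these is $q$, and $t$ does not depend on it. For almost all values of the other coordinates, $t'$ is bounded on a set in $U$, and hence constant on a set in $U$ by $\kappa$-completeness. By the Fubini property, $s\setminus\{q\}$ supports $t'$. This is a contradiction.

Finally, the identity function on $\kappa$ gives an embedding of $\mathbb Q$. ∎

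**Lemma 3.1.3.** *If $F$ is a diagram of cardinality less than $\kappa$, then $\mathrm{Ult}(F(\kappa))\cong F\circ\mathrm{Ult}(\kappa)$.*

*Proof.* An element at level $n$ on the right has the form $a[t_1,\dots,t_k]$, where $a\in F(k)$ and the $t_j$ are classes of functions $[\kappa]^n\to\kappa$. Send it to the class of
$$\bar\alpha\longmapsto a[t_1(\bar\alpha),\dots,t_k(\bar\alpha)].$$
Almost everywhere, the values of finitely many $t_j$ have the same order pattern as the $t_j$ themselves. So this is a well-defined embedding, natural in $n$.

Conversely, given a function $[\kappa]^n\to F(\kappa)$, write each of its values as $a[\bar\beta]$. There are fewer than $\kappa$ choices of $a$, so one of them occurs almost everywhere. Hence the embedding is surjective. ∎

## 3.2 Syntax and semantics

**Definition 3.2.1.** For a $\tau$-structure $B$, let
$$B^\sharp=\mathrm{Ult}(B)\circ Q.$$
The sentences of $\mathcal L^\sharp$ in the vocabulary $\tau$ are the first-order sentences in the vocabulary $\tau^\sharp$. Satisfaction is defined by
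$$B\models_\sharp\varphi\iff B^\sharp\models\varphi .$$

By Theorem 2.2.3(1), $B^\sharp\models\mathbb A_\tau$. Level $0$ of $B^\sharp$ is $\mathrm{Ult}(B)(Q(\emptyset))$, an elementary extension of $B$. The next lemma shows that its new elements do not interfere with quantification.

**Lemma 3.2.2.** *Let $\psi(x)$ be a $\tau^\sharp$-formula whose only free variable has level $0$. If $B^\sharp\models\exists x\,\psi(x)$, then $B^\sharp\models\psi(b)$ for some $b\in B$.*

*Proof.* By (H), $Q$ is the ordered sum of $Q(\emptyset)$ and a flower $Q'$ with $Q'(\emptyset)=\emptyset$. Level $0$ of the diagram $B'=\mathrm{Ult}(B)\circ Q'$ is $B$. So it is enough to show that $B'\preceq B^\sharp$.

For finite $X$, the Fubini property identifies $\mathrm{Ult}(B)(m+X)$ with the ultrapower of $\mathrm{Ult}(B)(X)$ by $U^m$, naturally in $m$ and $X$. The same holds for countable $X$, because a countably complete ultrapower commutes with countable directed unions.

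Hence, for an $m$-element set $c\subseteq Q(\emptyset)$, the $\tau^\sharp$-structure $\mathrm{Ult}(B)\circ(c+Q')$ is the ultrapower of $B'$ by $U^m$. As $c$ varies, these ultrapowers form an elementary directed system whose union is $B^\sharp$. ∎

**Proposition 3.2.3.** *$\mathcal L^\sharp$ is a logic which contains first-order logic. It is closed under Boolean operations, existential quantification, and relativization to predicate symbols.*

*Proof.* The construction of $B^\sharp$ commutes with isomorphisms, reducts and renamings. A first-order sentence is equivalent to its copy at level $0$. Boolean closure is immediate.

Let $\varphi$ involve an additional constant $c$. Replace the copy of $c$ at each level $n$ by the image of a variable $x$ under the map from level $0$ to level $n$. This gives a formula $\psi(x)$ such that $(B,b)\models_\sharp\varphi$ if and only if $B^\sharp\models\psi(b)$. By Lemma 3.2.2, $\exists x\,\psi(x)$ holds in $B$ exactly when some $(B,b)$ satisfies $\varphi$.

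Finally, suppose that predicate symbols pick out a substructure $A\subseteq B$. Their copies at all levels pick out $A^\sharp$ inside $B^\sharp$, and we relativize to these copies. ∎

Closure under substitution will follow from interpolation.

## 3.3 The representation theorem

**Theorem 3.3.1.** *Let $F$ be an absorbing diagram of cardinality less than $\kappa$, and let $C=F(Q(\kappa))$. Then $C^\sharp\equiv F$.*

*Proof.* Apply Lemma 3.1.3 to the diagram $F\circ Q$, whose value at $\kappa$ is $C$. This gives
$$C^\sharp=\mathrm{Ult}(C)\circ Q\ \cong\ F\circ Q\circ\mathrm{Ult}(\kappa)\circ Q .$$
By Lemma 3.1.2 and Proposition 1.3.2, the flower $\mathrm{Ult}(\kappa)\circ Q$ is closed. By Theorem 1.4.2, the flower $Y=Q\circ\mathrm{Ult}(\kappa)\circ Q$ is therefore generic. By Theorem 2.2.3(2), $C^\sharp\cong F\circ Y\equiv F$. ∎

# Chapter 4. Applications

In this chapter we complete the proof of the Main Theorem.

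## 4.1 Compactness and completeness

**Theorem 4.1.1.** *A finitely satisfiable set $\Phi$ of fewer than $\kappa$ sentences of $\mathcal L^\sharp$ has a model, of cardinality at most $\kappa$.*

*Proof.* Let $\tau$ be the vocabulary of $\Phi$, so that $|\tau|<\kappa$. Every $B^\sharp$ satisfies $\mathbb A_\tau$. Hence $\mathbb A_\tau\cup\Phi$ is finitely satisfiable as a first-order theory, and it has a model $F$ of cardinality less than $\kappa$. By Theorem 3.3.1, $F(Q(\kappa))\models_\sharp\Phi$. ∎

**Theorem 4.1.2.** *Let $\tau$ be finite. A sentence $\varphi$ in the vocabulary $\tau$ is valid in $\mathcal L^\sharp$ if and only if $\mathbb A_\tau\vdash\varphi$ in first-order logic. In particular, the valid sentences are recursively enumerable, and they do not depend on $\kappa$ or $U$.*

*Proof.* If $\mathbb A_\tau\vdash\varphi$, then every $B^\sharp$ satisfies $\varphi$. Otherwise $\mathbb A_\tau\cup\{\neg\varphi\}$ has a countable model, and Theorem 3.3.1 turns it into a counterexample. ∎

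## 4.2 Interpolation and definability

We use Craig's theorem in its many-sorted form [4], [6]: a valid first-order implication has an interpolant involving only the sorts and symbols common to the two vocabularies.

**Theorem 4.2.1 (Interpolation).** *Let $\varphi$ and $\psi$ be sentences of $\mathcal L^\sharp$ in vocabularies $\tau_1$ and $\tau_2$, with $\varphi\models_\sharp\psi$. There is a sentence $\theta$ of $\mathcal L^\sharp$ in the vocabulary $\tau_1\cap\tau_2$ such that $\varphi\models_\sharp\theta$ and $\theta\models_\sharp\psi$.*

*Proof.* We may assume that $\tau_1$ and $\tau_2$ are finite. We claim that the first-order theory
$$\mathbb A_{\tau_1}\cup\{\varphi\}\cup\mathbb A_{\tau_2}\cup\{\neg\psi\}$$
is inconsistent.

Suppose that it has a countable model $F$. Every sort and symbol belongs to $\tau_1$ or to $\tau_2$, so $F$ is a diagram of $(\tau_1\cup\tau_2)$-structures. It need not be absorbing, but we can still form the structure $C=F(Q(\kappa))$.

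The $\tau_i$-reduct of $C$ is $F_i(Q(\kappa))$, where $F_i$ is the $\tau_i^\sharp$-reduct of $F$. Each $F_i$ is absorbing. Two applications of Theorem 3.3.1 give $C\models_\sharp\varphi$ and $C\models_\sharp\neg\psi$. This contradicts the hypothesis and proves the claim.

By first-order compactness and interpolation, there is a sentence $\theta$ in the vocabulary $\tau_1^\sharp\cap\tau_2^\sharp=(\tau_1\cap\tau_2)^\sharp$ such that
$$\mathbb A_{\tau_1}\vdash\varphi\to\theta\qquad\text{and}\qquad\mathbb A_{\tau_2}\vdash\theta\to\psi .$$
By Definition 3.2.1, $\theta$ is a sentence of $\mathcal L^\sharp$ in the vocabulary $\tau_1\cap\tau_2$. Both implications are valid by Theorem 4.1.2. ∎

By the usual arguments, $\mathcal L^\sharp$ also satisfies Beth's definability theorem, and Robinson's consistency theorem for theories of size less than $\kappa$.

**Corollary 4.2.2.** *$\mathcal L^\sharp$ is a regular logic.*

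*Proof.* Suppose that we wish to substitute a formula $\chi(\bar x)$ of $\mathcal L^\sharp$ for a relation symbol $R$ in a sentence $\varphi(R)$. After renaming, we may assume that $R$ does not occur in $\chi$. By Proposition 3.2.3 there is a sentence $\delta(R)$ expressing $\forall\bar x\,(R\bar x\leftrightarrow\chi(\bar x))$. For a fresh symbol $R'$ we have
$$\delta(R)\wedge\varphi(R)\ \models_\sharp\ \delta(R')\to\varphi(R').$$
An interpolant holds exactly when $\varphi$ holds of the relation defined by $\chi$. Function symbols are treated through their graphs. Combining substitution with Proposition 3.2.3 gives relativization to arbitrary formulas. ∎

## 4.3 Expressive power

**Proposition 4.3.1.** *For each $n\ge1$ and each $n$-ary relation symbol $R$ on one sort, there is a sentence of $\mathcal L^\sharp$ which holds exactly when some set $X$ of cardinality $\kappa$ satisfies $X^n\subseteq R$.*

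*Proof.* Let $m=\max(n,2)$. An element $z$ at level $1$ has images $z_0,\dots,z_{m-1}$ at level $m$. Take the sentence asserting that, for some $z$, these images are distinct and every $n$-tuple from them satisfies $R$.

Suppose that $X$ exists. An injection $\kappa\to X$ represents an element $a\in\mathrm{Ult}(B)(1)$. If $\iota:\mathbb Q\to Q$ is an embedding, then $z=a[\iota(0)]$ is a witness.

Conversely, write a witness as $z=a[\bar c,\bar y]$, where the points $\bar c$ of $Q$ have empty support and the points $\bar y$ have support $\{0\}$. Let $f$ represent $a$. By (H), the images of these points in $Q(m)$ are arranged as $\bar c<\bar y^0<\dots<\bar y^{m-1}$. So there is $H\in U$ with the following property: for any tuples $\bar\gamma<\bar\alpha^0<\dots<\bar\alpha^{m-1}$ from $H$, the elements $f(\bar\gamma,\bar\alpha^i)$ are distinct and all their $n$-tuples satisfy $R$.

Fix $\bar\gamma$, and choose $\kappa$ successive tuples $\bar\alpha^\xi$ from $H$ above it. Then $X=\{f(\bar\gamma,\bar\alpha^\xi):\xi<\kappa\}$ is as required. ∎

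For $n=1$ this is the quantifier "there are at least $\kappa$ many". It is not first-order definable, by the Löwenheim–Skolem theorem. This completes the proof of the Main Theorem.

The same quantifier shows that the bound in Theorem 4.1.1 is sharp: a structure of size less than $\kappa$ cannot contain $\kappa$ distinct constants.

**Corollary 4.3.2.** *If there is a measurable cardinal, then countable compactness, recursive enumerability and interpolation do not characterize first-order logic, even when taken together. If there are arbitrarily large measurable cardinals, then for every $\lambda$ some proper regular extension of first-order logic has interpolation and is compact for theories of size at most $\lambda$.*
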